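# A short proof of the stability of multidimensional viscous shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen proved that the uniform Evans condition implies nonlinear stability of planar viscous shocks for symmetric hyperbolic–parabolic systems with variable multiplicities. The low-frequency part of that proof rests on the Kreiss symmetrizers of Guès, Métivier, Williams and Zumbrun. We replace this theory by a lemma of linear algebra, an integration by parts and Cauchy's theorem. The argument covers all dimensions $d\ge2$, uses no hypothesis on multiplicities or glancing, and removes a loss of $t^{1/4}$ from the decay rates.

## 1. The theorem

### Setting

Write points of $\mathbb R^d$, $d\ge2$, as $(x,y)\in\mathbb R\times\mathbb R^{d-1}$, with $\partial_1=\partial_x$. For a matrix $M$, put $\operatorname{Re}M=(M+M^*)/2$. Let $\bar U(x)$, with $\bar U(\pm\infty)=U_\pm$, be a stationary shock profile of
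$$\partial_t\tilde U+\sum_j\partial_jF^j(\tilde U)=\sum_{j,k}\partial_j\big(\mathcal B^{jk}(\tilde U)\partial_k\tilde U\big).\tag{1.1}$$
Here $\tilde U=(\tilde U^I,\tilde U^{II})\in\mathbb R^{n-r}\times\mathbb R^r$, and the first $n-r$ rows of $\mathcal B^{jk}$ vanish. We assume that a lower block-triangular change of variables $\tilde W(\tilde U)$ puts (1.1) in the form
$$A^0\partial_t\tilde W+\sum_jA^j\partial_j\tilde W=\sum_{j,k}\partial_j(B^{jk}\partial_k\tilde W)+\big(0,O(|\nabla\tilde W|^2)\big),\tag{1.2}$$
and that the following hold.

- **(A1)** $A^0$ is block diagonal, symmetric and positive definite. The matrices $A^1_{11}$ and $A^j(U_\pm)$ are symmetric.
- **(A2)** At $U_\pm$, for $\eta\in\mathbb R^d\setminus0$, no eigenvector of $(A^0)^{-1}\sum\eta_jA^j$ lies in the kernel of $\sum\eta_j\eta_kB^{jk}$.
- **(A3)** $B^{jk}=\operatorname{diag}(0,B^{jk}_{22})$ and $\operatorname{Re}\sum\eta_j\eta_kB^{jk}_{22}\ge c|\eta|^2$.
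- **(H0)** All coefficients are $C^{s+1}$. With $s_0=[(d-1)/2]+2$, we take $s\ge s_0$ for linear stability and $s\ge s_0+2$ for nonlinear stability.
- **(H1)** The eigenvalues of $A^1_{11}$ are nonzero, of one sign and of constant multiplicity.
- **(H2)** $dF^1(U_\pm)$ is invertible.
- **(H3)** The profiles near $\bar U$ that connect $U_\pm$ form a smooth manifold of dimension $l$.

These are the hypotheses of Nguyen [N], without the assumption (H4′) described below. As in [N], they are meant in the sense of Zumbrun [Z2, Z3]. Thus (A3), printed in [N] with $\Re\sigma$, is positivity of the symmetric part. Also, [Z3] takes every $A^j_{11}$ symmetric. This can matter only for the quoted facts (F2) and (F3), which we use just as [N] does.

Let $i_+$ be the number of negative eigenvalues of $dF^1(U_+)$, and $i_-$ the number of positive eigenvalues of $dF^1(U_-)$. As in [N], the shock is of pure type. It is either *Lax or overcompressive*, with $l=i_++i_--n\ge1$, or *undercompressive*, with $i_++i_-\le n$ and $l=1$.

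Let $\partial_tU=LU$ be the linearization about $\bar U$, and let $L_\xi$, $\xi=(\xi_2,\dots,\xi_d)$, be the Fourier transform of $L$ in $y$. Put
$$\lambda=\gamma+i\tau,\qquad\zeta=(\lambda,\xi),\qquad\rho=|\zeta|,\qquad\kappa=|\gamma|+\rho^2.$$
The equation $L_\xi U=\lambda U$ is a first-order system of size $n+r$. For $\gamma\ge0$ and $\zeta\ne0$, its solutions decaying at $+\infty$ and at $-\infty$ form spaces whose dimensions add up to $n+r$. The Evans function $D(\zeta)$ is the determinant at $x=0$ of bases of these spaces. We take each basis orthonormal at $x=0$. The uniform Evans condition is:

- **(D)** For $\gamma\ge0$ and $\zeta\neq0$, we have $D(\zeta)\ne0$, and $|D(\zeta)|\ge c\rho^l$ when $\rho$ is small.

The version of (D) stated in [N] implies this one; see the remark in Section 4.

**Theorem 1.** *Assume (A1)–(A3), (H0)–(H3) and (D). Let $\mu=(d-1)/4$ and $2\le p\le\infty$.*

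*(a) For every type of shock and every $d\ge2$,*
$$\|e^{tL}U_0\|_{2}\le C(1+t)^{-\mu}\|U_0\|_{L^1\cap L^2},\qquad\|e^{tL}U_0\|_p\le C(1+t)^{-2\mu(1-1/p)}\|U_0\|_{L^1\cap H^{s_0}}.$$

*(b) Let the shock be Lax or overcompressive with $d\ge2$, or undercompressive with $d\ge4$. If $\varepsilon=\|\tilde U(0)-\bar U\|_{L^1\cap H^s}$ is small enough, the solution of (1.1) is global, and $U=\tilde U-\bar U$ satisfies*
$$\|U(t)\|_{H^s}\le C\varepsilon(1+t)^{-\mu},\qquad\|U(t)\|_p\le C\varepsilon(1+t)^{-2\mu(1-1/p)}.$$

### Earlier results

Zumbrun [Z1, Z2, Z3] obtained these rates under two more hypotheses: constant multiplicity of the characteristics (H4), and a condition on the glancing set (H5). Guès, Métivier, Williams and Zumbrun [G1] developed an approach by degenerate Kreiss symmetrizers.

Nguyen [N, Theorems 1.7 and 1.8], using the symmetrizers of [G2], dropped (H5) and weakened (H4) to a condition (H4′) that also allows totally nonglancing crossings. The resulting rates are slower by $t^{1/4}$. They require $d\ge3$, and $d\ge5$ for nonlinear stability of undercompressive shocks. A separate argument under (H4′) and (H5) gives the rates above and covers $d=2$ [N, Theorem 1.10]. More recent work, such as [WW, HX], treats particular Navier–Stokes systems. I know of no simpler proof of the general theorem.

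### What is new

Theorem 1 contains all three theorems of [N]. Its proof uses no Kreiss symmetrizers, block structure, diagonalization of glancing modes or pointwise Green function bounds. It has three steps.

1. A small correction of the energy flux $A^1$ makes the slow modes dissipative (Section 3).
2. We solve the resolvent equation on each half-line with a dissipative boundary condition, and remove the jump at $x=0$ by Cramer's rule (Section 4).
3. The resulting bound is the real part of a holomorphic function. Cauchy's theorem controls its average in $\tau$, so glancing frequencies never have to be located (Section 5).

Comparison with a dissipative boundary condition is an idea from [G3], whose authors note that their result does not give the $L^1\to L^2$ bounds needed for long-time stability. Other borrowed devices are credited where they appear. Section 7 adds a by-product, the stability of undercompressive shocks for $d=3$, which [N] lists as open.

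### Quoted facts

We quote three standard results, all of which [N] also quotes. None uses (H4), (H4′) or (H5), and none is a low-frequency resolvent estimate.

**(F1) Conjugation** ([MZ]; [Z3, Lemma 3.13]). Let a matrix $\mathbb A(x,\zeta)$ be analytic in $\zeta$ near $0$ and converge to $\mathbb A_+(\zeta)$ at a uniform exponential rate as $x\to+\infty$. For small $\zeta$, a change of unknown $T(x,\zeta)$ on $x\ge0$ transforms $\partial_x-\mathbb A$ into $\partial_x-\mathbb A_+$. Both $T$ and $T^{-1}$ are uniformly bounded and analytic in $\zeta$.

**(F2) High frequencies** [Z2, Proposition 5.7]. Take $\delta>0$ small, and then $\theta>0$ small. Define
$$\widehat{\mathcal S_{\rm lo}(t)f}(\cdot,\xi)=\frac{1_{|\xi|\le\delta}}{2\pi i}\int e^{\lambda t}(\lambda-L_\xi)^{-1}\hat f(\cdot,\xi)\,d\lambda.\tag{1.3}$$
The path runs from $-\theta\delta^2-i(\delta^2-|\xi|^2)^{1/2}$ to its conjugate, to the right of the spectrum. Then $\mathcal S_{\rm hi}(t)=e^{tL}-\mathcal S_{\rm lo}(t)$ satisfies
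$$\|\partial_x^j\partial_y^\beta\mathcal S_{\rm hi}(t)f\|_2\le Ce^{-ct}\|f\|_{H^{j+|\beta|}},\qquad j=0,1.$$

**(F3) Local existence and damping** [Z2, Proposition 5.9]. A small $H^s$ perturbation has a unique solution, which continues as long as $\|U\|_{H^s}$ stays small. During that time,
$$\|U(t)\|_{H^s}^2\le Ce^{-ct}\|U(0)\|_{H^s}^2+C\int_0^te^{-c(t-t')}\|U(t')\|_2^2\,dt'.$$

Below, $\langle\cdot,\cdot\rangle$ is the Hermitian product, linear in its first argument. Implicit constants do not depend on frequency, time or data. We write $X=L^2\cap L^\infty$ in the variable $x$.

## 2. Slow and fast variables

This reduction is standard. Let $J(x)=\partial\tilde U/\partial\tilde W$ along the profile, and put $U=Ju$. Then
$$LU=\sum_j\partial_j\Big(\sum_kb^{jk}\partial_ku-a^ju\Big),$$
with coefficients depending on $x$. Equation (1.2) comes from (1.1) by multiplication by the lower block-triangular matrix $\Sigma=A^0J^{-1}$. Hence $b^{jk}=\operatorname{diag}(0,\Sigma_{22}^{-1}B^{jk}_{22})$ and $a^1_{11}=\Sigma_{11}^{-1}A^1_{11}$. In particular, $b^{11}_{22}$ and $a^1_{11}$ are invertible. Set
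$$w=a^1u-b^{11}u',\qquad v=u^{II},\qquad Z=(w,v).$$
Then $Z$ and $(u,v')$ determine each other linearly, and
$$|U|\lesssim|w^I|+|v|,\qquad L_0U=-w',\qquad(L_\xi-L_0)U=O(|\xi|)Z\quad(|\xi|\le1).\tag{2.1}$$
The equation $(\lambda-L_\xi)U=f$ becomes
$$Z'=\mathbb A(x,\zeta)Z+\binom f0,\qquad\mathbb A(x,0)=\begin{pmatrix}0&0\\N(x)&M(x)\end{pmatrix},\tag{2.2}$$
with $\mathbb A$ polynomial in $\zeta$. From now on, $A^j$ and $B^{jk}$ are evaluated at the endstate under consideration.

The limits $M_\pm$ have no imaginary eigenvalue $i\eta$. Otherwise $A^1e=i\eta B^{11}e$ for some $e\ne0$. Pairing with $e$ and taking imaginary parts gives $\eta e^{II}=0$. So $A^1e=0$, contrary to (H2).

The matrices $M_\pm$ are the linearizations of the profile equation at $U_\pm$. By the stable manifold theorem, $\bar U$ and $\mathbb A$ converge exponentially. For the same reason, the tangent vectors to the manifold in (H3) give $l$ independent solutions of $L_0U=0$ that decay at both ends.

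The kernel of $\mathbb A_\pm(0)$ corresponds to the constant functions $u\in\mathbb C^n$. The other $r$ eigenvalues are those of $M_\pm$. For small $\zeta$, split $\mathbb A_\pm(\zeta)$ analytically into these two spectral groups, using $h=u$ as the coordinate on the first. Together with (F1), this gives a substitution $Z=T_\pm(x,\zeta)(h,p)$ on each half-line that turns (2.2) into
$$h'=H(\zeta)h+f_h,\qquad p'=P(\zeta)p+f_p,\qquad(f_h,f_p)=T_\pm^{-1}(f,0).\tag{2.3}$$
We call $h$ *slow* and $p$ *fast*. Here $H=O(\rho)$, and the spectrum of $P$ stays away from the imaginary axis. Every $u=e^{xH}h_0$ solves the limiting homogeneous equation, so
$$\lambda A^0+\sum_{j=1}^dA^jH_j=\sum_{j,k=1}^dB^{jk}H_jH_k,\qquad H_1=H,\quad H_j=i\xi_jI\ \ (j\ge2).\tag{2.4}$$

## 3. The slow modes are dissipative

The next lemma is a version of the Shizuta–Kawashima lemma [SK] that allows Jordan blocks. The separation argument is familiar from the Kalman–Yakubovich–Popov lemma [R].

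**Lemma 2.** *Let $G$ be a square matrix and $Q$ a Hermitian matrix. Suppose $\langle Qe,e\rangle>0$ for every eigenvector $e$ of $G$ with eigenvalue in $i\mathbb R$. Then $Q-\operatorname{Re}(KG)>0$ for some Hermitian $K$.*

*Proof.* Otherwise the affine space $\{Q-\operatorname{Re}(KG):K=K^*\}$ misses the open convex cone of positive definite matrices. A separating hyperplane gives $\Xi\ge0$, $\Xi\neq0$, with $\operatorname{tr}\big(\Xi(Q-\operatorname{Re}(KG))\big)\le0$ for all Hermitian $K$. Thus
$$\operatorname{tr}(\Xi Q)\le0,\qquad G\Xi+\Xi G^*=0.$$
Write $\Xi=\Phi\Phi^*$ with $\Phi$ injective. The second relation shows that $G$ preserves the range of $\Phi$, say $G\Phi=\Phi\Theta$, and then that $\Theta+\Theta^*=0$. Let $(z_j)$ be an orthonormal eigenbasis of $\Theta$. The vectors $e_j=\Phi z_j$ are eigenvectors of $G$ with imaginary eigenvalues. Hence $\operatorname{tr}(\Xi Q)=\sum\langle Qe_j,e_j\rangle>0$, a contradiction. ∎

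Let $\Omega=\{\zeta:0<\rho<\rho_0,\ \gamma>-\theta_0\rho^2\}$.

**Lemma 3.** *If $\rho_0,\theta_0>0$ are small, then for each $\zeta\in\Omega$ there is a Hermitian matrix $S=A^1+O(\rho)$ with $\operatorname{Re}(SH)\le-c\kappa$.*

No regularity of $S$ in $\zeta$ will be needed.

*Proof.* Write $(\tau,\xi)=\sigma\omega$, where $\sigma\ge0$ and $\omega=(\omega_0,\omega_2,\dots,\omega_d)$ is a unit vector. Put
$$G_1=-i(A^1)^{-1}\Big(\omega_0A^0+\sum_{j\ge2}\omega_jA^j\Big),\qquad G_j=i\omega_jI\ \ (j\ge2),\qquad Q=-\operatorname{Re}\sum_{j,k}B^{jk}G_jG_k.$$
By (2.4) and the symmetry of the $A^j$,
$$H=\sigma G_1+O(\kappa),\qquad\operatorname{Re}(A^1H)=-\gamma A^0-\sigma^2Q+O(\rho\kappa).$$

Suppose $G_1e=i\eta_1e$ with $\eta_1$ real and $e\ne0$. Put $\eta=(\eta_1,\omega_2,\dots,\omega_d)$. Then $(\omega_0A^0+\sum\eta_jA^j)e=0$, which forces $\eta\ne0$. By (A2), $e^{II}\ne0$. By (A3),
$$\langle Qe,e\rangle=\operatorname{Re}\Big\langle\sum\eta_j\eta_kB^{jk}e,e\Big\rangle>0.$$
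Lemma 2 gives $K$ with $Q-\operatorname{Re}(KG_1)\ge c>0$. The same $K$ works for nearby $\omega$, so by compactness we may take $K$ bounded and $c$ independent of $\omega$. For $S=A^1+\sigma K$, using $\sigma^2=\rho^2+O(\rho\kappa)$, we get
$$\operatorname{Re}(SH)\le-\gamma A^0-c\rho^2+C\rho\kappa.$$
This gives the claim when $\rho_0$ and $\theta_0$ are small. ∎

## 4. A holomorphic majorant for the resolvent

**Proposition 4.** *After decreasing $\rho_0$ and $\theta_0$, the resolvent $\mathcal R=(\lambda-L_\xi)^{-1}$ exists on $\Omega$. For each $\xi$ and each $f$ with $\|f\|_{L^1(\mathbb R)}\le1$, there is a holomorphic function $m$ on $\{\lambda:(\lambda,\xi)\in\Omega\}$ such that*
$$\rho^2\|\mathcal Rf\|_X^2\le\operatorname{Re}m(\lambda),\qquad|m(\lambda)|\lesssim\rho/\kappa.\tag{4.1}$$

*Proof.* Steps 1 and 2 are written for $x>0$. For $x<0$, reflect $x$ and change the signs of $H$, $S$, $A^1$ and $f_h$.

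Let $h\in W^{1,1}(0,\infty)$ solve $h'=Hh+f_h$. Integrating the derivatives of $\langle Sh,h\rangle$ and, as in [N], of $|h|^2$ gives
$$2c\kappa\|h\|_2^2\le\langle Sh(0),h(0)\rangle+2\operatorname{Re}\int_0^\infty\langle Sh,f_h\rangle\,dx,\tag{4.2}$$
$$\|h\|_\infty^2\lesssim\rho\|h\|_2^2+\|h\|_\infty\|f_h\|_1.\tag{4.3}$$

*Step 1: decaying slow solutions.* By Lemma 3, $H$ has no imaginary eigenvalue. Let $E$ be its stable subspace. Taking $f_h=0$ above gives
$$\|e^{xH}e\|_X\lesssim\rho^{-1}|e|\qquad(e\in E),\tag{4.4}$$
and shows that $S$ is positive definite on $E$. In the same way, $S$ is negative definite on the unstable subspace. So $\dim E$ is the number of positive eigenvalues of $S$, or equivalently of $A^1$.

Let $\mathcal N$ be the negative spectral subspace of $A^1$. Since $S=A^1+O(\rho)$, we have $S\le-c$ on $\mathcal N$. Hence $\mathbb C^n=E\oplus\mathcal N$, and since $S$ is bounded, the angle between the summands is bounded below.

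Project a fixed orthonormal basis of $\mathcal N^\perp$ onto $E$ along $\mathcal N$. This gives a basis of $E$ whose Gram matrix is bounded above and below. The basis is holomorphic in $\lambda$, because $E$ is the range of a Riesz projection of $H$.

*Step 2: a particular solution.* Solve the fast equation by convolution with its exponentially decaying Green kernel. Then $\|p\|_X\lesssim1$.

Solve the slow equation by convolution too, and add the unique decaying homogeneous solution that makes $h(0)\in\mathcal N$. The resulting $h$ is holomorphic in $\lambda$. By (4.2),
$$|h(0)|^2+\kappa\|h\|_2^2\le C_1\operatorname{Re}\int_0^\infty\langle Sh,f_h\rangle\,dx\lesssim\|h\|_\infty.\tag{4.5}$$
Insert this in (4.3). Since $\rho^2\le\kappa\le2\rho$, we obtain $\|h\|_\infty\lesssim\rho/\kappa\le1/\rho$.

Let $f_0$ be the value of $f_h$ at $\zeta=0$, so that $\|f_h-f_0\|_1\lesssim\rho$. Replacing $S$ by $A^1$ and $f_h$ by $f_0$ changes the integral in (4.5) by $O(\rho\|h\|_\infty)=O(1)$. Thus, for a large constant $C_2$, the holomorphic function
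$$m_+(\lambda)=C_2+C_1\int_0^\infty\langle A^1h,f_0\rangle\,dx$$
satisfies
$$1+|h(0)|^2+\rho^2\|h\|_X^2\le\operatorname{Re}m_+,\qquad|m_+|\lesssim\rho/\kappa.$$
Define $m_-$ likewise on $x<0$. We now have a solution $Z_0$ of (2.2) on $x\ne0$. Writing $[Z]=Z(0+)-Z(0-)$, it satisfies
$$|[Z_0]|^2+\rho^2\|Z_0\|_X^2\lesssim\operatorname{Re}(m_++m_-).\tag{4.6}$$

*Step 3: removing the jump.* On each half-line, take the decaying slow solutions given by the basis of Step 1, and a basis of decaying fast solutions that is analytic near $\zeta=0$. Extend each by zero to the other half-line. Let $\mathcal D(\zeta)$ be the square matrix whose columns are their jumps. It is bounded and holomorphic in $\lambda$, and $|\det\mathcal D|\asymp|D|$ for $\gamma\ge0$.

At $\zeta=0$ the slow part of a homogeneous solution is constant. So the $l$ decaying solutions of $L_0U=0$ are combinations of the fast solutions, and they have no jump. After a constant change of basis among the fast solutions, $l$ fast columns of $\mathcal D$ therefore vanish at $\zeta=0$. Listing them first, we have
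$$\mathcal D=\mathcal D^\sharp\operatorname{diag}(\rho I_l,I),\qquad|\mathcal D^\sharp|\lesssim1.\tag{4.7}$$

In particular, $|\det\mathcal D|\lesssim\rho^l$ on $\Omega$. Cauchy's estimate on discs of radius $\theta_0\rho^2/8$ gives
$$|\partial_\lambda\det\mathcal D|\lesssim\rho^{l-2}\qquad\text{for }\rho<\rho_0/2,\quad\gamma>-\theta_0\rho^2/2.$$
So the lower bound in (D) persists when $\gamma$ is a small negative multiple of $\rho^2$. After decreasing $\rho_0$ and $\theta_0$, we have $|\det\mathcal D^\sharp|\gtrsim1$ on $\Omega$. By Cramer's rule, $(\mathcal D^\sharp)^{-1}$ is bounded.

There is thus a unique combination $Z_1$ of our basis solutions with $[Z_1]=-[Z_0]$. Its slow coefficients are $O(|[Z_0]|)$ and its fast coefficients are $O(\rho^{-1}|[Z_0]|)$. The slow basis solutions have $X$-norm $O(\rho^{-1})$ by (4.4), and the fast ones have $X$-norm $O(1)$. Hence $\rho\|Z_1\|_X\lesssim|[Z_0]|$.

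The sum $Z_0+Z_1$ is the unique decaying solution of (2.2) on $\mathbb R$. For fixed $\zeta$ the same construction is bounded on $L^2$, so it gives the resolvent. Now (4.6) proves (4.1) with $m=C(m_++m_-)$. ∎

Since $\kappa\ge\rho^2$, (4.1) already gives $\|\mathcal Rf\|_X\lesssim\rho^{-3/2}\|f\|_1$, which is the key estimate of [N].

**Remark on (D).** In [N], the Evans function is formed from bases that extend continuously to $\rho=0$ in polar coordinates. It is assumed to vanish to exactly order $l$ in each direction of the closed half-sphere $\gamma\ge0$. Such bases change $|D|$ by a factor bounded above and below. In that setting $\mathcal D^\sharp$, whose construction did not use (D), also extends continuously, and its determinant does not vanish at $\rho=0$. Compactness then gives our form of (D).

## 5. Averaging and linear decay

Fix $\delta\ll\rho_0$ and $\theta\le\theta_0/2$ as in (F2), and put
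$$\lambda(z)=z+\theta(z^2-|\xi|^2).$$
By Proposition 4, for $\xi\ne0$ we may take the path in (1.3) to be the parabola of [Z1]:
$$\lambda=\lambda(i\tau)=i\tau-\theta(\tau^2+|\xi|^2),\qquad|(\tau,\xi)|\le\delta.$$
In the integrals below, $\mathcal R$ is evaluated on this path. For $0<|\xi|\le R\le\delta$, let $I_R=\{\tau:R/2<|(\tau,\xi)|\le R\}$.

**Lemma 5.** *For $f\in L^1(\mathbb R)$,*
$$\int_{I_R}\|\mathcal Rf\|_X^2\,d\tau\lesssim R^{-1}\|f\|_1^2,\qquad\text{and hence}\qquad\int_{I_R}\|\mathcal Rf\|_X\,d\tau\lesssim\|f\|_1.$$

*Proof.* Let $\|f\|_1=1$, and take $m$ from Proposition 4. Consider the half-disc $|z|\le2R$, $\operatorname{Re}z\ge0$. Since $|\lambda(z)-z|\le\theta(|z|^2+|\xi|^2)$ and $\delta$ is small, the point $(\lambda(z),\xi)$ satisfies
$$\rho\asymp|(z,\xi)|,\qquad\gamma>\operatorname{Re}z-2\theta\rho^2.$$
It therefore lies in $\Omega$, and $\kappa\ge\operatorname{Re}z$. So $|m(\lambda(z))|\lesssim R/\operatorname{Re}z$.

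We use the weight $\phi(z)=1+z^2/(4R^2)$ from Newman's proof of the prime number theorem [Ne]. On the semicircle, $|\phi|=\operatorname{Re}z/R$, so $\phi(z)m(\lambda(z))$ is uniformly bounded there. Cauchy's theorem gives
$$\int_{-2R}^{2R}\Big(1-\frac{\tau^2}{4R^2}\Big)\operatorname{Re}m(\lambda(i\tau))\,d\tau\lesssim R.$$
By (4.1), the integrand is nonnegative, and on $I_R$ it is at least $cR^2\|\mathcal Rf\|_X^2$. This proves the first bound. The second follows by Cauchy–Schwarz. ∎

Next we gain a factor $R$ for differentiated data, using the device of Kreiss and Kreiss [KK], as in [G1, N]. Write $g^\dagger=(g,\partial_xg^I)$.

**Lemma 6.** *For a Lax or overcompressive shock and $g\in W^{1,1}(\mathbb R)$,*
$$\int_{I_R}\|\mathcal Rg'\|_X\,d\tau\lesssim R\,\|g^\dagger\|_1.$$

*Proof.* By Step 1 above, $\mathcal D$ has $(n-i_+)+(n-i_-)=n-l$ slow columns. So it has $r+l$ fast columns. The $r$ fast columns not rescaled in (4.7) remain independent at $\zeta=0$, because $(\mathcal D^\sharp)^{-1}$ is bounded. At $\zeta=0$, decaying solutions have $w=0$. Hence every vector in $\mathbb C^r$ is the jump of an exponentially decaying solution of $v'=Mv$ on $x\ne0$.

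Solve $v'=Mv+Ng$ on each half-line, by (F1) and convolution, and remove the jump. This gives a solution on $\mathbb R$ with $\|v\|_{L^1\cap L^\infty}\lesssim\|g\|_1$. Let $V$ be the function $U$ corresponding to $Z=(g,v)$. By (2.1), $L_0V=-g'$ and
$$\|V\|_X\lesssim\|g^\dagger\|_1,\qquad\|V\|_1\lesssim\|g\|_1,\qquad\|(L_\xi-L_0)V\|_1\lesssim|\xi|\,\|g\|_1.$$
Moreover,
$$\mathcal Rg'=V-\lambda\mathcal RV+\mathcal R(L_\xi-L_0)V.$$
Integrate over $I_R$, which has measure at most $2R$. Lemma 5 applies to the last two terms because $V$ does not depend on $\lambda$. ∎

**Proof of Theorem 1(a).** Put $\|U\|_Y=\|\sup_y|U(\cdot,y)|\|_X$. This norm dominates $\|U\|_\infty$.

Split $\mathcal S_{\rm lo}=\sum_R\mathcal S_R$ over $R=2^{-k}\delta$, $k\ge0$, by restricting (1.3) to $\tau\in I_R$. The transform of $\mathcal S_R(t)f$ is supported in $|\xi|\le R$, a set of measure $CR^{4\mu}$. By Lemma 5,
$$\|\widehat{\mathcal S_R(t)f}(\cdot,\xi)\|_X\lesssim e^{-\theta R^2t/4}\|\hat f(\cdot,\xi)\|_1\le e^{-\theta R^2t/4}\|f\|_1.\tag{5.1}$$
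The $L^2_\xi$ norm of the left side controls $\|\mathcal S_Rf\|_2$, and its $L^1_\xi$ norm controls $\|\mathcal S_Rf\|_Y$. Since $\sum_RR^{2\alpha}e^{-cR^2t}\lesssim(1+t)^{-\alpha}$ for $\alpha>0$, we get
$$\|\mathcal S_{\rm lo}(t)f\|_2\lesssim(1+t)^{-\mu}\|f\|_1,\qquad\|\mathcal S_{\rm lo}(t)f\|_Y\lesssim(1+t)^{-2\mu}\|f\|_1.\tag{5.2}$$
By (F2) and the Sobolev embedding $H^1_x(H_y^{s_0-1})\subset Y$,
$$\|\mathcal S_{\rm hi}(t)f\|_2\lesssim e^{-ct}\|f\|_2,\qquad\|\mathcal S_{\rm hi}(t)f\|_Y\lesssim e^{-ct}\|f\|_{H^{s_0}}.\tag{5.3}$$
Adding these bounds and interpolating between $L^2$ and $L^\infty$ proves (a). ∎

For a Lax or overcompressive shock and $f=\partial_jg$, (5.1) holds with $Rg^\dagger$ in place of $f$ on the right. This is Lemma 6 if $j=1$, and follows from $|\xi|\le R$ otherwise. Therefore
$$\|\mathcal S_{\rm lo}(t)\partial_jg\|_2\lesssim(1+t)^{-\mu-\frac12}\|g^\dagger\|_1,\qquad\|\mathcal S_{\rm lo}(t)\partial_jg\|_Y\lesssim(1+t)^{-2\mu-\frac12}\|g^\dagger\|_1.\tag{5.4}$$
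Cauchy–Schwarz and Plancherel also give $\int_{|\xi|\le R}\|\widehat{g^\dagger}(\cdot,\xi)\|_1\,d\xi\lesssim R^{2\mu}\|g^\dagger\|_{L^1_x(L^2_y)}$. Hence
$$\|\mathcal S_{\rm lo}(t)\partial_jg\|_Y\lesssim(1+t)^{-\mu-\frac12}\|g^\dagger\|_{L^1_x(L^2_y)}.\tag{5.5}$$

## 6. Nonlinear stability

**Proof of Theorem 1(b).** We follow the usual iteration [Z2, N]. The perturbation satisfies
$$U(t)=e^{tL}U(0)+\int_0^te^{(t-t')L}f(t')\,dt',\qquad f=\sum_j\partial_jq_j,\tag{6.1}$$
where the $q_j$ are the quadratic Taylor remainders of the fluxes in (1.1). The first rows of $\mathcal B^{jk}$ vanish, so $q_j^I$ contains no derivative of $U$. While $\|U\|_{H^s}$ is small, Taylor's formula and the Sobolev product estimates give
$$|q_j^\dagger|\lesssim|U|(|U|+|\nabla U|),\qquad\|q_j^\dagger\|_1+\|f\|_{L^1\cap H^{s_0}}\lesssim\|U\|_{H^s}^2.\tag{6.2}$$
Let $\nu=\frac12$ for Lax and overcompressive shocks, and $\nu=0$ for undercompressive shocks. Our assumptions on $d$ say that $\mu\ge\frac14$ in the first case and $\mu\ge\frac34$ in the second.

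*The $H^s$ bound.* Put $\Lambda(t)=\varepsilon+\sup_{t'\le t}(1+t')^\mu\|U(t')\|_2$. By (F3),
$$\|U(t)\|_{H^s}\lesssim(1+t)^{-\mu}\Lambda(t).$$
Then (6.1), (6.2) and (5.2)–(5.4) give
$$\|U(t)\|_2\lesssim\varepsilon(1+t)^{-\mu}+\Lambda(t)^2\int_0^t(1+t-t')^{-\mu-\nu}(1+t')^{-2\mu}\,dt'.$$
Splitting at $t/2$ bounds the integral by a constant times
$$(1+t)^{-\mu-\nu}\int_0^t(1+t')^{-2\mu}dt'+(1+t)^{-2\mu}\int_0^t(1+t')^{-\mu-\nu}dt'.$$
In both cases the first integral is $O((1+t)^\nu)$ and the second is $O((1+t)^{1/4})$. So the sum is $O((1+t)^{-\mu})$, and $\Lambda\lesssim\varepsilon+\Lambda^2$. For small $\varepsilon$, continuity gives $\Lambda\lesssim\varepsilon$. By (F3), the solution is global and obeys the stated $H^s$ bound.

*The $L^p$ bounds.* The same estimates now give
$$\|U(t)\|_Y\lesssim\varepsilon(1+t)^{-2\mu}+\varepsilon^2\int_0^t(1+t-t')^{-2\mu-\nu}(1+t')^{-2\mu}\,dt'.$$
If $d\ge3$, then $2\mu+\nu>1$, and the right side is $O(\varepsilon(1+t)^{-2\mu})$.

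If $d=2$, the part $t'<t/2$ and the contribution of $\mathcal S_{\rm hi}$ still have this size. For the remaining part, use (5.5) together with
$$\|q_j^\dagger\|_{L^1_x(L^2_y)}\lesssim\|U\|_Y\|U\|_{H^1},$$
which follows from (6.2). Let $\Lambda_Y(t)=\sup_{t'\le t}(1+t')^{1/2}\|U(t')\|_Y$, which is finite because $H^s\subset Y$. The remaining part is at most
$$C\varepsilon\Lambda_Y(t)\int_{t/2}^t(1+t-t')^{-3/4}(1+t')^{-3/4}\,dt'\lesssim\varepsilon\Lambda_Y(t)(1+t)^{-1/2}.$$
Thus $\Lambda_Y\lesssim\varepsilon+\varepsilon\Lambda_Y$, and so $\Lambda_Y\lesssim\varepsilon$.

In every case $\|U(t)\|_\infty\lesssim\varepsilon(1+t)^{-2\mu}$. Interpolation with $L^2$ completes the proof. ∎

## 7. A by-product: undercompressive shocks in three dimensions

This section is not needed for Theorem 1. It combines Lemma 5 with a space-time $L^2$ iteration of the kind used in [KK, G1].

**Corollary 7.** *Global existence and the $H^s$ bound of Theorem 1(b) also hold for undercompressive shocks when $d=3$.*

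*Proof.* The proof of Lemma 5 also works with $\theta=0$. Deform the path in (1.3) to the segment $\{i\tau:|(\tau,\xi)|\le\delta\}$ and two horizontal segments. On the latter $\rho\ge\delta$, so they contribute $O((1+t)^{-1}\|f\|_1)$ in $L^2$. By Plancherel in $(t,y)$ and Lemma 5, the vertical part has squared space-time $L^2$ norm at most $C\sum_RR^{d-2}\|f\|_1^2\lesssim\|f\|_1^2$. With (5.3), this gives
$$\int_0^\infty\|e^{tL}f\|_2^2\,dt\lesssim\|f\|_{L^1\cap L^2}^2.$$
Put $\Psi(t)^2=\int_0^t\|U\|_{H^s}^2\,dt'$. Minkowski's inequality in (6.1), the bound (6.2) and the time integral of (F3) give $\Psi\lesssim\varepsilon+\Psi^2$. Hence $\Psi\lesssim\varepsilon$.

Now repeat the $L^2$ estimate of Section 6, with $\mu=\frac12$ and $\nu=0$. The part $t'<t/2$ of (6.1) is $O((1+t)^{-1/2}\Psi^2)$, and the part $t'>t/2$ is $O((1+t)^{-1/2}\Lambda^2)$. So again $\Lambda\lesssim\varepsilon+\Lambda^2$, and we conclude as before. ∎
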